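\documentclass{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\CC}{\mathfrak{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Prob}{Prob}

\title{Measure Equivalence of Thompson's Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We classify the Higman--Thompson groups up to measure equivalence. There are exactly three
classes: every $F_{n,r}$ is measure equivalent to $F$, every $T_{n,r}$ to $T$, and every
$V_{n,r}$ to $V$, while no two of $F$, $T$ and $V$ are measure equivalent. We also classify all
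finite direct products of these groups, and prove that none of $F$, $T$, $V$ is measure
equivalent to a product of two nonamenable groups. In particular, $F$ is not measure equivalent
to $F\times F$.

To separate the classes, we use infinite \emph{forests of charts} to control centralizers across
a coupling. Combined with the recently proved nonamenability of $F$, this shows that a coupling
remembers the order of the interval and the cyclic order of the circle.

To construct the equivalences, we use \emph{measured Cantor algebras}, together with a calculus
of moves that changes an $n$-ary algebra without changing its orbit relation.
\end{abstract}

\tableofcontents

\chapter{The Classification}

Belk's thesis \cite{Belk} studies the geometry of Thompson's group $F$ and its relatives through
forest and strand diagrams, and puts amenability first among the open problems. In 2026, $F$ was
shown to be nonamenable \cite{OAI}. The infinite amenable groups form a single measure
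equivalence class, so this says that $F$ is not in the class of $\ZZ$. We determine which of the
Thompson groups lie in the same class as one another.

Section 1 recalls the groups. Section 2 states the results and relates them to earlier work.

\section{Higman--Thompson Groups}

Fix $n\geq2$ and $r\geq1$. A \emph{diagram} is a pair of finite $n$-ary forests, each with $r$
roots, together with a bijection between their leaves. It defines a prefix-replacement
homeomorphism of $\{1,\ldots,r\}\times\{0,\ldots,n-1\}^{\mathbb N}$, and these homeomorphisms
form the group $V_{n,r}$. Allowing only bijections that preserve the cyclic order gives
$T_{n,r}$, and allowing only the order-preserving bijection gives $F_{n,r}$. These are the
\emph{Higman--Thompson groups} of \emph{types} $V$, $T$ and $F$ (see \cite{Hig} and \cite{Bro}).

For $n=2$ the groups do not depend on $r$, and they are Thompson's groups $V$, $T$ and $F$. We
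use their actions on the Cantor set $\CC=\{0,1\}^{\mathbb N}$, on the circle and on the interval
as in \cite{CFP}. In particular, the elements of $F$ supported in an interval with dyadic
endpoints form a copy of~$F$.

We need the following theorem. See \cite{KL} for an exposition.

\begin{theorem}[OpenAI \cite{OAI}]\label{nonamenable}
Thompson's group $F$ is not amenable.\quad\qedsymbol
\end{theorem}

\begin{convention}
Groups are countable and act on the left, and functions are composed from right to left. Measure
spaces are standard, and null sets are ignored.
\end{convention}

\section{Measure Equivalence}

Gromov \cite{Gro} introduced the following measurable counterpart of quasi-isometry.

\begin{definition}
A \emph{coupling} of groups $G$ and $H$ is a nonzero $\sigma$-finite measure space $\Omega$ with
commuting measure-preserving actions of $G$ and $H$, each of which has a fundamental domain of
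finite measure. If a coupling exists, then $G$ and $H$ are \emph{measure equivalent}.
\end{definition}

This is an equivalence relation. It respects direct products and preserves amenability. It has a
second description (see \cite{Fur} and \cite{Gab}):

\begin{theorem}\label{soe}
Two groups are measure equivalent if and only if they have free measure-preserving actions on
finite measure spaces whose orbit relations, restricted to suitable sets of positive measure, are
isomorphic by a map that scales the measure by a constant.\quad\qedsymbol
\end{theorem}

Here are our results.

\begin{theorem}[The Classification]\label{main}
Two Higman--Thompson groups are measure equivalent if and only if they have the same type.

More generally, two finite direct products of Higman--Thompson groups are measure equivalent if
and only if they have the same number of factors of each type.
\end{theorem}

\begin{theorem}\label{prime} \
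\begin{enumerate}
\item $F$ is not measure equivalent to a product of two nonamenable groups.
\item Neither $T$ nor $V$ is measure equivalent to a product of two infinite groups.
\end{enumerate}
\end{theorem}

We prove the ``only if'' half of theorem \ref{main} and all of theorem \ref{prime} in chapter 3,
using a theorem on centralizers from chapter 2. The ``if'' half is proved in chapter 4, which is
independent of the two chapters before it.

The closest earlier result is due to Tucker-Drob \cite{TD}, who showed that $F$ is measure
equivalent to $F\times\ZZ$. Thus ``nonamenable'' cannot be replaced by ``infinite'' in part (1)
of theorem \ref{prime}. Note also that an infinite amenable group is measure equivalent to its
square, so the classification contains theorem \ref{nonamenable}. We use that theorem and do not
give a new proof of it.

The most familiar invariants do not distinguish $F$, $T$ and $V$. All three have the Haagerup
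property \cite{Far}, and all of their $\ell^2$-Betti numbers vanish (see \cite{BFS} and
\cite{ST}). Our strategy follows Kida's work on mapping class groups \cite{Kida} in trying to
recognize stabilizers across a coupling. The idea of recovering a space from the stabilizers of
its open sets comes from Rubin \cite{Rub}. Rigidity of direct products under measure equivalence
was first proved, for negatively curved groups, by Monod and Shalom \cite{MS}.

For quasi-isometries, Burillo, Cleary and Stein \cite{BCS} constructed quasi-isometric embeddings
between the groups of type $F$. We do not settle the quasi-isometry classification (see
section~\ref{open}).

\chapter{Forests and Centralizers}

In this chapter we show that, if a subgroup on one side of a coupling has nonamenable
centralizer, then on the other side it behaves like a group that fixes an open set pointwise.
Section 1 makes this phrase precise. Section 2 introduces forests of charts, and section 3
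contains the proof.

\section{Comparing Subgroups}

Let $\Omega$ be a coupling of $G$ and $H$, and let $X$ be a fundamental domain for $H$. We
identify $X$ with $\Omega/H$, so that $G$ acts on it preserving the measure. We normalize this
measure to be a probability.

If $\Delta\leq H$ and $E\subset\Omega$ is $\Delta$-invariant, the \emph{$\Delta$-covolume} of $E$
is the measure of $E/\Delta$. It is equal to:
\begin{equation}\label{covolume}
\int_X\;\sum_{h\Delta\in H/\Delta}1_{hE}
\end{equation}

\begin{definition}
For $\Gamma\leq G$ and $\Delta\leq H$, let $\Omega(\Gamma,\Delta)$ be the essential union of all
$(\Gamma\times\Delta)$-invariant sets of finite $\Delta$-covolume. Define $\Omega(\Delta,\Gamma)$
in the same way, using $\Gamma$-covolume.
\end{definition}

This is a form of Popa's intertwining \cite{Popa}.

\begin{example}
Let $G=H=\Omega$, with the actions by left and right translation. Then $\Omega(\Gamma,\Delta)$
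contains the identity exactly when $\Gamma\cap\Delta$ has finite index in~$\Gamma$.
\end{example}

\begin{lemma}\label{compare}
Let $\Gamma,\Gamma'\leq G$ and $\Delta,\Delta'\leq H$.
\begin{enumerate}
\item $(g,h)\,\Omega(\Gamma,\Delta)=\Omega(g\Gamma g^{-1},h\Delta h^{-1})$ for $g\in G$ and
$h\in H$. Moreover, $\Omega(\Gamma,\Delta)$ grows when $\Gamma$ shrinks or $\Delta$ grows.
\item If $\Omega(\Gamma,\Delta)\cap\Omega(\Delta,\Gamma')$ has positive measure, then
$\Gamma\cap\Gamma'$ has finite index in $\Gamma$.
\item $\Omega(\Gamma,\Delta)\cap\Omega(\Gamma,\Delta')\subset\Omega(\Gamma,\Delta\cap\Delta')$.
\item If $\Gamma$ and $\Gamma'$ commute and $\Omega(\Gamma,\Delta)\cap\Omega(\Gamma',\Delta)$ has
positive measure, then so does $\Omega(\Gamma\Gamma',\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is immediate; when $\Delta$ grows, replace each invariant set by its saturation.

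For (2), choose a $(\Gamma\times\Delta)$-invariant set $E$ of finite $\Delta$-covolume and a
$(\Gamma'\times\Delta)$-invariant set $E'$ of finite $\Gamma'$-covolume that meet in positive
measure. Let $\gamma$ range over representatives for $\Gamma/(\Gamma\cap\Gamma')$. The sets
$(E\cap\gamma E')/\Delta$ all have the same positive measure, and they lie in the finite measure
space $E/\Delta$. By (\ref{covolume}) applied to $E'$ and $G$, almost every point lies in only
finitely many of them. Hence there are only finitely many representatives.

For (3), let $E$ and $E'$ be sets as in the definitions of $\Omega(\Gamma,\Delta)$ and
$\Omega(\Gamma,\Delta')$. The corresponding sums in (\ref{covolume}) are
$(\Gamma\times H)$-invariant functions on $\Omega$, finite almost everywhere. The part of
$E\cap E'$ where both are at most $k$ has $(\Delta\cap\Delta')$-covolume at most $k^2$.

For (4), choose subsets $E,E'$ of $\Omega/\Delta$ of finite measure, invariant under $\Gamma$ and
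$\Gamma'$ respectively, that meet in positive measure. Project $1_E$ onto the $\Gamma'$-invariant
vectors of $L^2(\Omega/\Delta)$. The result is invariant under $\Gamma\Gamma'$, and it is nonzero
because $\langle1_E,1_{E'}\rangle>0$. The set where its absolute value exceeds a small
$\epsilon>0$ is invariant and has finite positive measure.
\end{proof}

\section{Forests of Charts}

For a nonempty binary word $u$, let $e_u\colon\CC\to\CC$ be the map $z\mapsto uz$. A \emph{chart}
is a map of the form $ve_u$, where $v\in V$. The \emph{descendants} of a chart $w$ are the charts
$we_u$. We say that a set of charts \emph{covers} if their images cover $\CC$.

Let $\mathcal W$ be the countable set of all charts. The group $V$ acts on $\mathcal W$ by
composition, and the stabilizer of a chart is the pointwise stabilizer of its image. Let $S$ be
the set of all the charts $e_u$. Then:
\begin{equation*}
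vS\bigtriangleup S\text{ is finite for every }v\in V
\end{equation*}
Charts are essentially the hyperplanes of Farley's cube complex (see \cite{Far} and \cite{Hug}).

\begin{definition}
A \emph{forest} is a set of charts in which any two distinct members either have disjoint images,
or are such that one is a descendant of the other.
\end{definition}

For example, any subset of a translate $vS$ is a forest. The forests form a closed $V$-invariant
subset $\mathcal F$ of $\{0,1\}^{\mathcal W}$.

Two members of a forest belong to the same \emph{tree} if both are equal to, or descended from, a
single member. Different trees of a forest cover disjoint open sets. A tree need not have a root.
However, it always has an integer \emph{level} function, unique up to an additive constant, such
that $we_u$ lies $|u|$ levels below $w$ whenever both are members.

Let $\mathcal Z$ be the set of sequences $(\Phi_0,\Phi_1,\ldots)$ of forests whose union covers.
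Let $\mathcal K$ be the countable set of finite sets of charts that cover. Note that $V$ acts on
$\mathcal K$ with finite stabilizers. The next proposition extracts a finite cover from a point
of $\mathcal Z$ in an almost equivariant way.

\begin{proposition}\label{extract}
There are Borel maps $m_j\colon\mathcal Z\to\Prob(\mathcal K)$ such that:
\begin{equation*}
\lim_{j\to\infty}\bigl\|m_j(vz)-v\,m_j(z)\bigr\|_1=0\qquad\text{for all $z\in\mathcal Z$ and $v\in V$}
\end{equation*}
\end{proposition}
\begin{proof}
Consider an indexed open cover of $\CC$ in which each point lies in at most $k$ members. Let
$\ell$ be the least size of a subcover. There are at most $k^\ell$ subcovers of size $\ell$,
since each can be found by repeatedly picking an uncovered point and then choosing a member that
contains it. The members of these subcovers make up a finite subcover, which we call
\emph{canonical}.

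Given $z=(\Phi_0,\Phi_1,\ldots)$, let $k$ be least such that $\Phi_0,\ldots,\Phi_{k-1}$ cover.
The trees of these forests give an open cover of multiplicity at most $k$. Let $t_1,\ldots,t_d$
be the trees in its canonical subcover. Fix an enumeration of $\mathcal W$, and give the first
chart of each $t_i$ level $0$.

For $L\in\ZZ^d$, take from each $t_i$ the charts that are maximal among those of level at most
$L_i$. The charts taken from one tree have disjoint images. By compactness, the charts taken
from all the trees cover as soon as every $L_i$ is large. Let $C(z,L)\in\mathcal K$ be their
canonical subcover. (If they do not cover, let $C(z,L)$ be some fixed element of $\mathcal K$.)

Let $m_j(z)$ be the distribution of $C(z,L)$ for $L$ uniform in $\{j,\ldots,2j\}^d$. Only the
normalization of the levels fails to be equivariant. So, after matching $t_i$ with $vt_i$, there
is a vector $L'$ depending on $z$ and $v$ such that $C(vz,L+L')=v\,C(z,L)$ for all large $L$. The
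result follows.
\end{proof}

\section{The Centralizer Theorem}

For $H\leq V$ and $w\in\mathcal W$, let $H_w$ denote the stabilizer of $w$ in $H$.

\begin{theorem}\label{centralizer}
Let $\Omega$ be a coupling of a group $G$ with a subgroup $H$ of $V$. Let $\Gamma$ and $\Lambda$
be commuting subgroups of $G$, with $\Lambda$ nonamenable. Then:
\begin{equation*}
\Omega=\bigcup_{w\in\mathcal W}\Omega(\Gamma,H_w)
\end{equation*}
\end{theorem}

The rest of this section is devoted to the proof. The complement of the union is invariant under
$\Gamma$, $\Lambda$ and $H$, by lemma \ref{compare}(1). Suppose that it has positive measure, and
replace $\Omega$ by it. We will use only the actions of these three groups, and we will show that
$\Lambda$ is amenable.

Let $\pi\colon\Omega\to H$ be the map that takes the value $h$ on $hX$, and put:
\begin{equation*}
S_\omega=\pi(\omega)S
\end{equation*}
A \emph{field} is a measurable $H$-equivariant map defined on $\Omega$. For instance,
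$\omega\mapsto S_\omega$ is a field of forests, and for each $\lambda\in\Lambda$:
\begin{equation*}
B_\lambda(\omega)=S_\omega\bigtriangleup S_{\lambda\omega}
\end{equation*}
is a field of finite sets of charts. Probabilities of $H$-invariant events are computed in~$X$.

\begin{lemma}\label{mixing}
There is a sequence $\gamma_k\in\Gamma$ such that, for any two fields $K,K'$ of finite sets of
charts and either choice of sign:
\begin{equation*}
\mathbb P\bigl(K(\omega)\cap K'(\gamma_k^{\pm1}\omega)\neq\emptyset\bigr)\to0
\end{equation*}
\end{lemma}
\begin{proof}
The group $\Gamma$ acts unitarily on the Hilbert space of fields
$\xi\colon\Omega\to\ell^2(\mathcal W)$ with $\int_X\|\xi\|^2<\infty$. Suppose $\xi$ is invariant.
For each chart $w$, the function $\omega\mapsto\xi(\omega)(w)$ is $(\Gamma\times H_w)$-invariant
and square-integrable on $\Omega/H_w$. Since $\Omega(\Gamma,H_w)$ is null, this function
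vanishes. Hence there are no nonzero invariant vectors, and the closed convex hull of every orbit
contains $0$.

Exhaust $\mathcal W$ by finite sets $K_1\subset K_2\subset\cdots$, and let $\xi_k(\omega)$ be the
indicator function of $\pi(\omega)K_k$. By the above, some translate of $\xi_k$ has inner product
less than $1/k$ with $\xi_k$. That is, for some $\gamma_k\in\Gamma$:
\begin{equation*}
\int_X\bigl|\pi(\omega)K_k\cap\pi(\gamma_k\omega)K_k\bigr|<\frac1k
\end{equation*}
The same then holds for $\gamma_k^{-1}$. Finally, $K(\omega)$ and $K'(\omega)$ are contained in
$\pi(\omega)K_k$ with probability tending to $1$, and $\gamma_k$ preserves the measure.
\end{proof}

Pass to a subsequence along which $\varphi(S_{\gamma_k^{\pm1}\omega})$ converges weak$^*$ in
$L^\infty(\Omega)$, for both signs and every continuous function $\varphi$ on $\mathcal F$. The
limits have the form $\int\varphi\,d\eta^\pm_\omega$, where $\eta^+$ and $\eta^-$ are fields of
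probability measures on $\mathcal F$.

These fields are $\Lambda$-invariant. To see this, note that $\lambda$ commutes with $\gamma_k$,
so:
\begin{equation*}
S_{\gamma_k\omega}\bigtriangleup S_{\gamma_k\lambda\omega}=B_\lambda(\gamma_k\omega)
\end{equation*}
By lemma \ref{mixing}, on each translate $hX$ the measure of the set where
$B_\lambda(\gamma_k\omega)$ contains a given chart tends to $0$. Taking for $\varphi$ the
functions that depend on finitely many charts, we get $\eta^+_{\lambda\omega}=\eta^+_\omega$. The
argument for $\eta^-$ is the same.

Let $N^\pm_\omega$ be the set of charts that have probability $0$ of belonging to an
$\eta^\pm_\omega$-random forest. Define a field of forests by:
\begin{equation*}
P_k(\omega)=S_\omega\cap S_{\gamma_k\omega}\cap N^+_\omega\cap N^-_{\gamma_k\omega}
\end{equation*}

\begin{lemma}\label{frozen}
For each $\lambda\in\Lambda$, we have $\mathbb P\bigl(P_k(\lambda\omega)=P_k(\omega)\bigr)\to1$.
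\end{lemma}
\begin{proof}
Fix a chart $w$. By weak$^*$ convergence, the set of $\omega\in X$ for which
$w\in N^\pm_\omega\cap S_{\gamma_k^{\pm1}\omega}$ has measure tending to $0$. Outside a subset of
$X$ of arbitrarily small measure, $B_\lambda(\omega)$ lies in a fixed finite set. Therefore:
\begin{equation}\label{avoid}
\mathbb P\bigl(B_\lambda(\omega)\cap N^\pm_\omega\cap S_{\gamma_k^{\pm1}\omega}\neq\emptyset\bigr)\to0
\end{equation}

Now suppose that $w$ lies in $P_k(\omega)$ but not in $P_k(\lambda\omega)$. The fields $N^\pm$
are $\Lambda$-invariant, so $w$ is missing either from $S_{\lambda\omega}$ or from
$S_{\lambda\gamma_k\omega}$. In the first case the event in (\ref{avoid}) occurs at $\omega$ with
the sign $+$. In the second case it occurs at $\gamma_k\omega$ with the sign $-$. Hence
$P_k(\omega)\subset P_k(\lambda\omega)$ with probability tending to $1$. Applying this to
$\lambda^{-1}$ gives the reverse inclusion.
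\end{proof}

\begin{proof}[Proof of Theorem \ref{centralizer}]
Fix $\epsilon>0$ and a finite set $\Sigma\subset\Lambda$. Choose $k$ so that the probability in
lemma \ref{frozen} exceeds $1-\epsilon$ for all $\lambda\in\Sigma$. For each $\omega$, consider
the random sequence of forests:
\begin{equation*}
z_\omega=\bigl(P_k(\omega),\Phi_1,\Phi_2,\ldots\bigr)
\end{equation*}
where the $\Phi_i$ are independent with distribution
$\frac12\bigl(\eta^+_\omega+\eta^-_{\gamma_k\omega}\bigr)$.

The set $S_\omega\cap S_{\gamma_k\omega}$ covers, since it is cofinite in $S_\omega$. Each of its
charts either lies in $P_k(\omega)$ or has positive probability of lying in $\Phi_1$. Thus
$z_\omega\in\mathcal Z$ almost surely. The distribution of $z_\omega$ is a field, and it is the
same at $\omega$ and $\lambda\omega$ whenever $P_k(\lambda\omega)=P_k(\omega)$.

For $\omega\in X$, let $p_j(\omega)\in\Prob(\mathcal K)$ be the expectation of $m_j(z_\omega)$,
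and extend $p_j$ to a field. If $\omega\in X$ and $P_k(\lambda\omega)=P_k(\omega)$, then
$p_j(\lambda\omega)$ is the expectation of $h\,m_j(h^{-1}z_\omega)$, where
$h=\pi(\lambda\omega)$. By proposition \ref{extract} and dominated convergence, for large $j$:
\begin{equation*}
\int_X\bigl\|p_j(\lambda\omega)-p_j(\omega)\bigr\|_1<3\epsilon\qquad\text{for all }\lambda\in\Sigma
\end{equation*}

Since $H$ acts on $\mathcal K$ with finite stabilizers, there is an equivariant map
$\mathcal K\to\Prob(H)$. We may therefore assume that $p_j$ takes values in $\Prob(H)$. Let
$f(\omega)$ be the mass that $p_j(\omega)$ gives to the identity. Then $f$ is a probability
density on $\Omega$, and $\|f\circ\lambda-f\|_1<3\epsilon$ for $\lambda\in\Sigma$. Integrating
$f$ over the translates of a fundamental domain for $\Lambda$ gives a probability measure on
$\Lambda$ that is $3\epsilon$-invariant under $\Sigma$. Hence $\Lambda$ is amenable, a
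contradiction.
\end{proof}

\chapter{Rigidity}

In this chapter we tell the three types apart. Section 1 proves a zero-one law for tuples of
intervals. Section 2 uses it to count the factors of a product, and section 3 proves theorem
\ref{prime}.

\section{Pieces and Patterns}

Let $G$ be a finite direct product of copies of $F$, $T$ and $V$. It acts on a disjoint union of
Cantor sets, one \emph{component} for each factor. Identifying the components with the sets
$u\CC$ of a partition of $\CC$ makes $G$ a subgroup of $V$.

\begin{definition}
A \emph{piece} is one of the following:
\begin{enumerate}
\item In an $F$ component, a closed interval in $(0,1)$ with distinct dyadic endpoints.
\item In a $T$ component, a closed arc with distinct dyadic endpoints.
\item In a $V$ component, a nonempty proper clopen subset.
\end{enumerate}
A tuple of pieces is \emph{separated} if its entries are pairwise disjoint and do not cover any
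component. Its \emph{pattern} records the component of each entry, the linear order of the entries
in each $F$ component, and their cyclic order in each $T$ component.
\end{definition}

We also regard intervals and arcs as clopen subsets of the Cantor set. Every nonempty clopen set
contains a piece. The standard transitivity properties of $F$, $T$ and $V$ show that $G$ is
transitive on the separated tuples with a given pattern.

\begin{lemma}\label{zeroone}
Let $G$ act on a finite measure space, preserving the measure. Suppose that each separated tuple
$\mathbf a$ with a given pattern is assigned a measurable set $Y(\mathbf a)$, in such a way that:
\begin{enumerate}
\item $gY(\mathbf a)=Y(g\mathbf a)$ for all $g\in G$, and
\item $Y(\mathbf a)\subset Y(\mathbf a')$ whenever $\mathbf a'$ is obtained by shrinking the
entries of $\mathbf a$.
\end{enumerate}
Then all of the sets $Y(\mathbf a)$ agree up to null sets.
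\end{lemma}
\begin{proof}
By transitivity the sets all have the same measure, so the inclusion in (2) is an equality. It
remains to join any two tuples by a chain of separated tuples, where each step shrinks or
enlarges the entries. In an $F$ or $T$ component, slide the intervals into position in small
steps. In a $V$ component, shrink both tuples until together they form a separated tuple, and
pass through their entrywise union.
\end{proof}

\section{$F$, $T$ and $V$ are not Measure Equivalent}

\begin{theorem}\label{rigid}
Let $G$ and $H$ be finite direct products of copies of $F$, $T$ and~$V$. If $G$ and $H$ are
measure equivalent, then they have the same number of factors of each type.
\end{theorem}

Let $\Omega$ be a coupling. We use the letter $a$ for pieces of $G$ and the letter $c$ for pieces
of $H$, and we write $G_a$ and $H_c$ for the pointwise stabilizers. For $\omega\in\Omega$, define:
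\begin{equation*}
\begin{aligned}
c\prec_\omega a\quad&\Leftrightarrow\quad\omega\in\Omega(G_a,H_c)\\
a\prec_\omega c\quad&\Leftrightarrow\quad\omega\in\Omega(H_c,G_a)
\end{aligned}
\end{equation*}
These relations behave like inclusions between subsets of a single space:

\begin{lemma}\label{inclusion}
For almost every $\omega$, the following statements hold, as do the corresponding statements with
$G$ and $H$ interchanged.
\begin{enumerate}
\item The relation $c\prec_\omega a$ persists when $c$ shrinks or $a$ grows.
\item For every $a$ there is a $c$ with $c\prec_\omega a$.
\item If $a'\prec_\omega c\prec_\omega a$, then $a'\subset a$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are countably many pieces, so we may treat one instance at a time. Statement (1) follows
from lemma \ref{compare}(1).

The group $G_a$ commutes with the group of elements supported in $a$. The latter contains $F$, so
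it is nonamenable by theorem \ref{nonamenable}. By theorem \ref{centralizer}, almost every
$\omega$ lies in some $\Omega(G_a,H_w)$. Any piece $c$ in the image of $w$ then satisfies (2).

If $a'\prec_\omega c\prec_\omega a$ on a set of positive measure, then $G_a\cap G_{a'}$ has
finite index in $G_a$, by lemma \ref{compare}(2). If $a'\setminus a$ were nonempty, it would
support an element of infinite order. This element lies in $G_a$, and none of its nontrivial
powers lies in $G_{a'}$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $N_\ell(G)$ be the number of patterns of $\ell$-tuples for $G$. We will show that
$N_\ell(H)\leq N_\ell(G)$.

Let $\tau$ be a pattern for $H$, and let $\mathbf a=(a_1,\ldots,a_\ell)$ be separated. Let
$Y(\mathbf a,\tau)$ be the set of $\omega$ such that every tuple $(c_1,\ldots,c_\ell)$ with
$c_i\prec_\omega a_i$ for all $i$ is separated and has pattern $\tau$. This set is $H$-invariant,
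so we may view it as a subset of $\Omega/H$. Lemma \ref{zeroone} applies, and shows that up to
null sets it depends only on $\tau$ and the pattern of $\mathbf a$. Fix an $\omega$ that avoids
all of these null sets and satisfies lemma \ref{inclusion}.

Given $\tau$, choose a separated tuple $(c_1,\ldots,c_\ell)$ with this pattern, and choose pieces
$a_i\prec_\omega c_i$. Suppose that some piece $a$ lay in both $a_i$ and $a_j$, where $i\neq j$.
Then any $c\prec_\omega a$ would lie in both $c_i$ and $c_j$, which is impossible. So, after
shrinking its entries, $\mathbf a$ is separated. Any piece $c\prec_\omega a_i$ lies in $c_i$, and
therefore $\omega\in Y(\mathbf a,\tau)$.

Assign to $\tau$ the pattern of $\mathbf a$. If $\tau'$ is assigned the same pattern, then
$\omega$ lies in both $Y(\mathbf a,\tau)$ and $Y(\mathbf a,\tau')$, so $\tau=\tau'$ by lemma
\ref{inclusion}(2). Thus $N_\ell(H)\leq N_\ell(G)$, and equality holds by symmetry.

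Finally, suppose $G$ has $k$ factors, of which $f$ are copies of $F$ and $t$ are copies of~$T$.
Then:
\begin{equation*}
N_1(G)=k,\qquad N_2(G)=k^2+f,\qquad N_3(G)=k^3+3f(k-1)+5f+t
\end{equation*}
These three numbers determine $k$, $f$ and $t$.
\end{proof}

\section{Direct Products}

\begin{proof}[Proof of Theorem \ref{prime}]
Let $H$ be $F$, $T$ or $V$, and let $\Omega$ be a coupling of $G=\Gamma\times\Lambda$ with $H$.
Since $H$ is nonamenable, we may assume that $\Lambda$ is nonamenable.

By theorem \ref{centralizer}, the sets $\Omega(\Gamma,H_c)$ cover $\Omega$ as $c$ ranges over the
pieces. They are $G$-invariant, because $\Gamma$ is normal in $G$. Applying lemma \ref{zeroone}
to the action of $H$ on $\Omega/G$, we find that they all agree. Hence:
\begin{equation*}
\Omega(\Gamma,H_c)=\Omega\qquad\text{for every piece }c
\end{equation*}

If $H$ is $T$ or $V$, then finitely many pieces cover $\CC$, so $\Omega(\Gamma,\{1\})=\Omega$ by
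lemma \ref{compare}(3). Thus $\Gamma$ preserves a set of finite positive measure. Since $\Gamma$
has a fundamental domain, it must be finite. This proves (2).

Now suppose that $H=F$ and that $\Gamma$ is nonamenable as well. Then also
$\Omega(\Lambda,H_c)=\Omega$, so $\Omega(G,H_c)$ has positive measure by lemma \ref{compare}(4).
Since $\Omega(H,G)=\Omega$, lemma \ref{compare}(2) implies that $H_c$ has finite index in $H$.
This is false, which proves (1).
\end{proof}

\chapter{Measured Cantor Algebras}

In this chapter we prove the following theorem. Together with theorem \ref{rigid}, it completes
the classification.

\begin{theorem}\label{flexible}
For all $n\geq2$ and $r\geq1$, the groups $F_{n,r}$, $T_{n,r}$ and $V_{n,r}$ are measure
equivalent to $F$, $T$ and $V$ respectively.
\end{theorem}

A Cantor algebra is a set $X$ with a bijection $X\to X^n$ (see \cite{Hig}, or section 1.6 of
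\cite{Belk}). In section 1 we define a measured version that has several sorts of elements.
Sections 2 and 3 give moves, in the spirit of Tietze transformations, that do not change the
orbit relation. In section 4 we use these moves to bring a binary algebra and an $n$-ary algebra
into the same form.

We treat the three types together. An \emph{allowed permutation} of a tuple is the identity for
type $F$, a cyclic permutation for type $T$, and any permutation for type~$V$.

\section{Systems}

Fix an integer $m\geq2$. A \emph{letter} is a nonatomic measure space $\tau$ of finite positive
measure $|\tau|$, together with a \emph{degree} in $\ZZ/m$. A \emph{word} is a finite product of
letters. It carries the product measure, and its degree is the sum of the degrees of its letters.
A \emph{sum} is a countable disjoint union of words of the same degree, called its
\emph{summands}. The same word may occur as a summand many times.

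\begin{definition}
A \emph{system} is a finite set of letters, together with a \emph{rule} $E_\tau$ for each letter
$\tau$. This is a measure isomorphism from $\tau$ onto a sum of the same degree, all of whose
summands have length at least two.
\end{definition}

A point of a word is a tuple. To \emph{expand} an entry $x\in\tau$ is to replace it by the entries
of $E_\tau(x)$, and the inverse operation is a \emph{contraction}. Two tuples are \emph{related}
if they are joined by expansions, contractions and allowed permutations. Expansions of different
entries commute. Hence two tuples are related if and only if they have iterated expansions that
agree up to an allowed permutation. Such a pair of expansions, with the permutation, is a
\emph{diagram} between the tuples.

\begin{lemma}\label{free}
For almost every tuple, any diagram from the tuple to itself consists of the same expansion
twice, with the identity permutation.
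\end{lemma}
\begin{proof}
The iterated expansions of a tuple form an infinite planar forest with an entry at each node. It
suffices to show that these entries are distinct. Conditioned on any finite sequence of expansions
and the summands that occur in them, the resulting entries are independent and nonatomic. So
incomparable nodes almost surely have distinct entries. Suppose a node had the same entry as its
descendant at address $u$. Choose a child $i$ of the node that is not the first step of $u$. Then
the incomparable nodes at addresses $i$ and $ui$ would have the same entry.
\end{proof}

\begin{example}\label{algebra}
Let $X$ be a nonatomic probability space with a measure isomorphism $X\to X^n$. An element of
$F_{n,r}$, $T_{n,r}$ or $V_{n,r}$ acts on $X^r$ by expanding along its first forest, permuting,
and contracting along its second forest. This action preserves the measure. Its orbits are the
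classes of related $r$-tuples, and it is free by the argument of lemma \ref{free}.
\end{example}

We say that two systems have the \emph{same form} if their letters correspond, with equal
measures, and their rules have corresponding lists of summands.

\begin{proposition}\label{sameform}
Suppose two systems have the same form, and let $w$ and $w'$ be corresponding words. Suppose that
the relations on $w$ and $w'$ are restrictions of the orbit relations of free measure-preserving
actions of groups $G$ and $G'$ on finite measure spaces. Then $G$ and $G'$ are measure equivalent.
\end{proposition}
\begin{proof}
The \emph{shape} of an entry is the record of which summands occur in all of its iterated
expansions. The distribution of the shape depends only on the form of the system. For
corresponding letters $\tau$ and $\tau'$, let $\widetilde\tau$ be their relatively independent
product over the space of shapes. The pairs of rules make the letters $\widetilde\tau$ into a
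third system of the same form, which projects onto the other two.

Expansions, contractions and permutations lift along both projections. If two related tuples have
the same projection, then lemma \ref{free}, applied to the projected diagram, shows that they are
equal. Hence $\widetilde w\to w$ maps each class bijectively onto a class.

Let $Y$ be the union of the $G$-translates of $w$. Choose a measurable map $\psi\colon Y\to w$
that is the identity on $w$ and sends each point into its own orbit. Let $\widetilde Y$ be the
set of pairs $(y,z)$ with $y\in Y$ and $z\in\widetilde w$ lying over $\psi(y)$. Give it the finite
measure obtained by integrating the conditional measures of the fibers over $Y$. Define
$g(y,z)=(gy,z')$, where $z'$ is the unique point over $\psi(gy)$ related to $z$. The lifted moves
preserve the measure both upstairs and downstairs, so they preserve the conditional measures.
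Hence this free action of $G$ preserves the measure. Its orbit relation restricts to the given
relation on $\widetilde w$.

The same construction works for $G'$, so theorem \ref{soe} applies.
\end{proof}

\section{Three Moves}

Let $\mathcal B$ be a set of letters in a system. We will use the following moves.
\begin{description}
\item[Rewriting.] For each $\tau\in\mathcal B$, replace $E_\tau$ by $\theta_\tau E_\tau$. Here
$\theta_\tau$ is a measure isomorphism between sums that changes each tuple by finitely many
expansions and contractions, using only the rules of letters outside $\mathcal B$.
\item[Iteration on the left.] For each $\tau\in\mathcal B$, declare at least one summand of
$E_\tau$ to be \emph{terminal}, in such a way that every other summand begins with a letter of
$\mathcal B$. The new rule for $\tau$ applies $E_\tau$, and then keeps expanding the first entry
until the expansion just made gives a terminal summand. This happens almost surely.
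\emph{Iteration on the right} is defined symmetrically.
\item[Elimination.] Suppose that the process of expanding all entries with letters in $\mathcal B$
almost surely terminates, and let $s$ denote its result. Discard the letters in $\mathcal B$, and
replace each remaining rule $E_\tau$ by $sE_\tau$.
\end{description}

\begin{lemma}\label{moves}
Rewriting and iteration do not change the relation. Elimination replaces the relation by its
restriction to words in the remaining letters.
\end{lemma}
\begin{proof}
For rewriting, the old and new expansions of an entry are related by rules that have not changed.

For iteration, each new expansion is a sequence of old ones. Conversely, suppose that the old
expansion of $x$ is not terminal, and write it as $(y,u)$ where $y$ is the first entry. The new
expansion of $x$ is then the new expansion of $y$ followed by $u$. So the old expansion is a new
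expansion followed by a new contraction.

For elimination, apply $s$ to a chain of moves between two tuples in the remaining letters.
Expansions of letters in $\mathcal B$ disappear, the other expansions become new expansions, and
allowed permutations become allowed permutations. The converse is clear.
\end{proof}

\section{Flexible Rules}

A single rule can supply a large family of rewritings.

\begin{definition}
Let $A$ be a letter of degree $1$ whose rule has the form $E_A\colon A\to AUA$ for some sum $U$.
The rule is \emph{flexible} if:
\begin{enumerate}
\item Every word of degree $1$ that begins and ends with $A$ can be contracted to $A$ using
$E_A$, either at once, or after expanding its first and last letters (whichever summands occur).
\item For every $d\in\ZZ/m$, some summand of $E_A$ has the form $uAv$, where $u$ and $v$ are
possibly empty words and $u$ has degree $d$.
\end{enumerate}
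\end{definition}

\begin{proposition}\label{match}
Suppose $E_A$ is flexible. Let $U_1$ and $U_2$ be sums with the same degree and the same finite
measure, all of whose summands begin and end with $A$. Then there is a measure isomorphism
$U_1\to U_2$ that changes each tuple by finitely many expansions and contractions using $E_A$
alone.
\end{proposition}
\begin{proof}
Call a subset of $A$ a \emph{cylinder} if it is defined by prescribing the summands in a finite
sequence of expansions using $E_A$. Contracting a word to $A$ identifies it with a cylinder.

Let $d$ be the common degree, and fix a summand $uAv$ of $E_A$ in which $u$ has degree $d-1$.
Given a tuple in $U_i$, keep expanding its first entry until this summand occurs. The resulting
word is $u$, followed by a word of degree $1$ that begins and ends with $A$. By condition (1), we
obtain an isomorphism:
\begin{equation*}
U_i\;\to\;u\times C_i
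\end{equation*}
where $C_i$ is a countable disjoint union of copies of cylinders. The spaces $C_1$ and $C_2$ have
the same measure.

Now $F$ acts on $A$, preserving the measure. A tree diagram expands $x\in A$ along its first
tree, using only the two outer copies of $A$ in $AUA$, to get a point of $AUAU\cdots UA$. It then
contracts along its second tree. The points of $U$ that appear in these expansions are independent
and identically distributed. They are indexed by the set $D$ of dyadic rationals in $(0,1)$, and
$F$ permutes them through its action on $D$. This gives a factor map $A\to U^D$. The action of
$F$ on $U^D$ is ergodic, because $D$ is a single infinite orbit.

Every cylinder is measurable with respect to this factor. By ergodicity, any two sets of positive
measure in the factor have subsets of positive measure that differ by an element of $F$. The
usual exhaustion argument therefore cuts $C_1$ into countably many parts, and moves them by
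elements of $F$ to form a partition of~$C_2$.
\end{proof}

\section{The Standard System}

Let $\beta=1/(4m)$, and let $\alpha$ satisfy $0<\alpha<1/4$. Consider two letters $A$ and $B$ of
degree $1$, with $|A|=\alpha$ and $|B|=\beta$. Since $\alpha^k\to0$, there are sums of powers of
$A$ with any prescribed degree and any prescribed positive measure. The same is true for $B$. Fix
two sums of degree $-1$:
\begin{enumerate}
\item $U_A$ is a sum of powers of $B$, of measure $1/\alpha$.
\item $U_B$ has measure $1/\beta$. It contains every word in $A$ and $B$ of degree $-1$ that
begins and ends with $A$, and its remaining summands are powers of $A$. (One copy of each such
word contributes a total of at most $\sum_{k\geq1}(\alpha+\beta)^k\leq1$.)
\end{enumerate}
A system is \emph{standard} if it has these two letters, and its rules have the form:
\begin{equation*}
A\to A\,U_A\,A\qquad\text{and}\qquad B\to B\,U_B\,B
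\end{equation*}

Any rule of the second form is flexible on the alphabet $\{A,B\}$. For if we expand both ends of
a word $BwB$ of degree $1$, we get $B\,(uBwBu')\,B$, where $u$ and $u'$ are summands of $U_B$. The
word in parentheses is again a summand of $U_B$, so condition (1) holds. Condition (2) is clear.

\begin{theorem}\label{standard}
Suppose that $n-1$ divides $m$. For every sufficiently small $\alpha$, there are a nonatomic
probability space $X$ with a measure isomorphism $X\to X^n$, and a standard system whose letters
are subsets of $X$, with the following property. Two tuples with entries in $A\cup B$ are related
in the standard system if and only if they are related using $X\to X^n$.
\end{theorem}
\begin{proof}
Let $N=m/(n-1)$. For small $\alpha$ we can choose $p,q\in(0,1)$ such that:
\begin{equation*}
pq=\alpha N,\qquad(1-p)(1-q)=\beta N,\qquad p<q/m
\end{equation*}
Indeed, the second equation gives $q$ as a continuous function of $p$ that tends to
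$1-\beta N\geq3/4$ as $p\to0$.

A \emph{label} is a triple $(s,t,i)$. Here $s,t\in\{a,b\}$ are the \emph{left} and \emph{right
marks}, and the degree $i$ is one of the $N$ elements of $\ZZ/m$ congruent to $1$ modulo $n-1$.
The \emph{product} of $n$ labels has the left mark of the first, the right mark of the last, and
the sum of the degrees. Choose a random label by making its coordinates independent, with
$\mathbb P(s=a)=p$, with $\mathbb P(t=a)=q$, and with $i$ uniform. The product of $n$ independent
random labels has this same distribution.

Let $X$ be the space of labelings of the infinite $n$-ary tree in which each node carries the
product of the labels of its children. Give it the measure for which the labels on any one level
are independent and random. Passing to the $n$ subtrees is a measure isomorphism $X\to X^n$.
Partitioning $X$ according to the label of the root gives a system with one letter for each
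label. Put:
\begin{equation*}
A=(a,a,1)\qquad\text{and}\qquad B=(b,b,1)
\end{equation*}
These have measures $\alpha$ and $\beta$. We now apply moves in six steps. By lemma \ref{moves},
the relation on tuples with entries in $A\cup B$ never changes.

\medskip
\emph{Step 1}:\quad Rewrite $E_A$ by expanding the last entry until its letter is $A$. The last
entry always has right mark $a$, and after each expansion it lies in $A$ with probability $p/N$.
So this process terminates.

\medskip
\emph{Step 2}:\quad Call a letter \emph{bad} if it has left mark $a$ and is not $A$. Eliminate
the bad letters. This is possible because the expected number of bad children of any bad letter
is at most:
\begin{equation*}
\Bigl(1-\frac qN\Bigr)+(n-1)p<1
\end{equation*}
What remains is $A$, together with the set $\mathcal B$ of letters with left mark $b$.

We claim that $E_A$ is now flexible. Each of its summands ends with $A$ and begins with a letter
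of left mark $a$, which must be $A$. Consider a word of degree $1$ and length at least two that
begins and ends with $A$. Suppose that no proper suffix of length at least two has degree $1$ and
begins with $A$. The length of the word is congruent to $1$ modulo $n-1$. So in the original
system we can contract it to $A$ by repeatedly contracting the last $n$ letters, and none of the
intermediate letters produced is $A$. Hence the word is a summand of $E_A$.

Condition (1) follows: keep contracting the shortest suffix of length at least two that has
degree $1$ and begins with $A$. We also see that $A^{m+1}$ and $AB^{m-1}A$ are summands of $E_A$,
and the first of these gives condition (2).

\medskip
\emph{Step 3}:\quad Iterate the rules of $\mathcal B$ on the left, declaring a summand terminal
if it begins with $BA$. Every summand begins with a letter of $\mathcal B$. A terminal summand
arises whenever the first child is $B$ and the second child has left mark $a$, and this has
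positive probability for each letter of $\mathcal B$. Afterwards, every summand of these rules
begins with $BA$.

\medskip
\emph{Step 4}:\quad Iterate the rules of $\mathcal B$ on the right, declaring a summand terminal
if it ends with $A$ or with $AB$. We must check that each $\tau\in\mathcal B$ has a terminal
summand.

If $\tau$ has right mark $a$, its last child can be $A$. If $\tau$ has right mark $b$ and
$n\geq3$, its last two children can be $A$ and $B$. If $\tau$ has right mark $b$ and $n=2$, its
second child can be $B$ while its first child has right mark $a$. That first child is expanded in
step 3, and its own last child can be $A$.

This iteration does not disturb the initial $BA$. Also, the last letter of a summand of $E_\tau$
always has the same right mark as $\tau$. Therefore, the rules of $\mathcal B$ now have the form:
\begin{equation*}
\tau\to B\,W_\tau\quad\text{(right mark $a$)}\qquad\text{or}\qquad
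\tau\to B\,W_\tau\,B\quad\text{(right mark $b$)}
\end{equation*}
where $W_\tau$ is a sum whose summands begin and end with $A$.

\medskip
\emph{Step 5}:\quad Rewrite the rules of $\mathcal B$ using proposition \ref{match} for $E_A$.
The sum $W_B$ has degree $-1$ and measure $1/\beta$, so we may replace it by $U_B$. For every
other $\tau\in\mathcal B$, replace $W_\tau$ by a sum of powers of $A$ with the same degree and
measure. These rules now involve only $A$ and $B$, so we may eliminate all of the other letters.

\medskip
\emph{Step 6}:\quad The rule for $B$ is now $B\to BU_BB$, which is flexible. The summands of
$E_A$ still begin and end with $A$, and they still include $AB^{m-1}A$. Iterate $E_A$ on the left,
declaring a summand terminal if it begins with $AB$. Then iterate it on the right, declaring a
summand terminal if it ends with $BA$. The rule becomes $A\to AWA$, where the summands of $W$
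begin and end with $B$. The sum $W$ has degree $-1$ and measure $1/\alpha$. By proposition
\ref{match} for $E_B$, we may replace it by $U_A$. The resulting system is standard.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flexible}]
We may assume that $n\geq3$. Put $m=n-1$, and apply theorem \ref{standard} with arity $n$ and with
arity $2$, using the same small $\alpha$ and the same sums $U_A$ and $U_B$. We obtain two systems
of the same form. By example \ref{algebra}, the relation on the word $A^r$ in the first system is
a restriction of the orbit relation of a free action of $F_{n,r}$, $T_{n,r}$ or $V_{n,r}$,
according to the type. In the second system, the same is true for $F_{2,r}\cong F$,
$T_{2,r}\cong T$ or $V_{2,r}\cong V$. Now apply proposition \ref{sameform}.
\end{proof}

\section{Open Problems}\label{open}

Proposition \ref{match} gives no bound on the number of moves that it uses. Thus theorem
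\ref{flexible} does not produce quasi-isometries.

\begin{question}
Is $F_{3,1}$ quasi-isometric to $F$? Is there a coupling of these groups whose cocycles have
integrable word length?
\end{question}

In the other direction, the proofs in chapters 2 and 3 need no integrability, but they do need an
invariant measure. A quasi-isometry between nonamenable groups need not provide one, so our
results do not answer the following:

\begin{question}
Is $F$ quasi-isometric to $T$, or to $F\times F$?
\end{question}

\begin{thebibliography}{Popa}

\bibitem[BFS]{BFS} U.~Bader, A.~Furman and R.~Sauer, Weak notions of normality and vanishing up
to rank in $L^2$-cohomology, \emph{Int. Math. Res. Not.} (2014).

\bibitem[Belk]{Belk} J.~Belk, \emph{Thompson's Group $F$}, Ph.D. thesis, Cornell University,
2004. arXiv:0708.3609.

\bibitem[Bro]{Bro} K.~Brown, Finiteness properties of groups, \emph{J. Pure Appl. Algebra} 44
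(1987).

\bibitem[BCS]{BCS} J.~Burillo, S.~Cleary and M.~Stein, Metrics and embeddings of generalizations
of Thompson's group $F$, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem[CFP]{CFP} J.~Cannon, W.~Floyd and W.~Parry, Introductory notes on Richard Thompson's
groups, \emph{Enseign. Math.} 42 (1996).

\bibitem[Far]{Far} D.~Farley, Proper isometric actions of Thompson's groups on Hilbert space,
\emph{Int. Math. Res. Not.} (2003).

\bibitem[Fur]{Fur} A.~Furman, Orbit equivalence rigidity, \emph{Ann. of Math.} 150 (1999).

\bibitem[Gab]{Gab} D.~Gaboriau, Examples of groups that are measure equivalent to the free group,
\emph{Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem[Gro]{Gro} M.~Gromov, Asymptotic invariants of infinite groups, in \emph{Geometric Group
Theory}, vol.~2, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Hig]{Hig} G.~Higman, \emph{Finitely Presented Infinite Simple Groups}, Notes on Pure
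Mathematics 8, Australian National University, 1974.

\bibitem[Hug]{Hug} B.~Hughes, Local similarities and the Haagerup property, with an appendix by
D.~Farley, \emph{Groups Geom. Dyn.} 3 (2009).

\bibitem[Kida]{Kida} Y.~Kida, Measure equivalence rigidity of the mapping class group,
\emph{Ann. of Math.} 171 (2010).

\bibitem[KL]{KL} S.-h.~Kim and Y.~Lodha, A note on the proof of nonamenability of $F$,
arXiv:2610.18360.

\bibitem[MS]{MS} N.~Monod and Y.~Shalom, Orbit equivalence rigidity and bounded cohomology,
\emph{Ann. of Math.} 164 (2006).

\bibitem[OAI]{OAI} OpenAI, Thompson's group $F$ is nonamenable, preprint, September 2026.
Available at github.com/openai/math.

\bibitem[Popa]{Popa} S.~Popa, Strong rigidity of $\mathrm{II}_1$ factors arising from malleable
actions of $w$-rigid groups, I, \emph{Invent. Math.} 165 (2006).

\bibitem[Rub]{Rub} M.~Rubin, On the reconstruction of topological spaces from their groups of
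homeomorphisms, \emph{Trans. Amer. Math. Soc.} 312 (1989).

\bibitem[ST]{ST} R.~Sauer and W.~Thumann, $L^2$-invisibility and a class of local similarity
groups, \emph{Compos. Math.} 150 (2014).

\bibitem[TD]{TD} R.~Tucker-Drob, Invariant means and the structure of inner amenable groups,
\emph{Duke Math. J.} 169 (2020).

\end{thebibliography}

\end{document}
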